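\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\ii}{{\rm i}}
\newcommand{\fS}{\mathfrak S}

\begin{document}

\title[Generic growth of Sobolev norms on the sphere]{Generic unbounded growth of Sobolev norms for the nonlinear Schr\"odinger equation on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing quintic Schr\"odinger equation on the round sphere $\Sp$ has global solutions which are unbounded in Sobolev spaces above the energy space. This behaviour is typical among zonal solutions: for all but countably many $s\in(1,21/20)$, it occurs for a dense $G_\delta$ set of zonal data in $H^s$. The equation has no potential, forcing or external parameter, and the data need not be small. The proof uses a symplectic intersection argument to place a growing wave packet on top of a solution whose dynamics is unknown.
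\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long time behaviour of the equation
\begin{equation}\label{nls}\tag{NLS}
\ii\partial_tu+\Delta u=|u|^4u,\qquad t\in\R,\quad x\in\Sp .
\end{equation}
It is globally well posed in $H^s(\Sp)$ for every $s\ge1$, by Herr \cite{He} for small energy and by Pausader, Tzvetkov and Wang \cite{PTW} in general. The conservation laws bound the $H^1$ norm. The question is whether the higher norms stay bounded too.

A function on $\Sp$ is \emph{zonal} if it depends only on the distance to a fixed pole. Zonal functions form a closed subspace $H^s_z$ of $H^s(\Sp)$, invariant under the flow.

\begin{theorem}\label{thm:main}
There is an at most countable set $\Sigma$ such that, for every $s\in(1,\frac{21}{20})\setminus\Sigma$, the data $u_0\in H^s_z$ whose solution of \eqref{nls} satisfies
\begin{equation}\label{unbounded}
\limsup_{t\to+\infty}\|u(t)\|_{H^s}=+\infty
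\end{equation}
form a dense $G_\delta$ subset of $H_z^s$.
\end{theorem}

\begin{corollary}
For these $s$, \eqref{nls} has solutions satisfying \eqref{unbounded} with $\|u_0\|_{H^s}$ arbitrarily small. No nonempty bounded invariant subset of $H^s_z$, and in particular no invariant torus, is Lyapunov stable in $H^s$.
\end{corollary}

One part of the proof works for all $s>1$ and gives growth by any finite factor.

\begin{theorem}\label{thm:finite}
For all $s>1$ and $R>1$ there are a smooth solution of \eqref{nls} and a time $T>0$ with $\|u(0)\|_{H^s}\le R^{-1}$ and $\|u(T)\|_{H^s}\ge R$.
\end{theorem}

Most long time results on spheres concern stability. Feola and Gr\'ebert \cite{FG} proved reducibility, and hence boundedness of Sobolev norms, for linear Schr\"odinger equations with small quasi-periodic perturbations. See \cite{FGN} for Zoll manifolds and \cite{BGMR} for $t^\epsilon$ bounds under general time dependence. Quasi-periodic solutions of nonlinear equations on spheres are constructed in \cite{BCP,CHP,GP}. Such results leave open what happens to the solutions near an invariant torus over infinite times, and what a typical solution does.

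On tori, Bourgain \cite{B00} asked whether \eqref{unbounded} can occur. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained growth by any finite factor for the cubic equation on $\mathbb T^2$ (see also \cite{GK}), and pointed out the further question of genericity. Hani \cite{Ha} observed that, by Baire's theorem, genericity would follow from instability near a dense set of data. We use this observation. Unbounded orbits were found on $\R\times\mathbb T^2$ in \cite{HPTV}, and recently on the square torus by Chen \cite{Ch}. They are generic for the integrable Szeg\H o equation \cite{GG}. We have found in the literature neither an unbounded global solution of a defocusing Schr\"odinger equation on a sphere, nor a genericity theorem with $s>1$ for a globally well posed one on a compact manifold.

Our method gives no rate of growth and does not decide whether $\Sigma$ is empty. It uses both the zonal symmetry and the criticality of the quintic power.

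\medskip
\noindent{\bf Scheme of the proof.}
Suppose that the orbits starting near some $u_*$ are uniformly bounded in $H^s$, and likewise in $H^\sigma$ for some $\sigma>s$. We reach a contradiction in three steps.

1) We construct a wave packet $v$ of frequency $K\gg1$ whose $H^s$ norm goes from small to large in a time $T\sim K^{4(s-1)}$ (Section \ref{sec:packet}). As $K\to\infty$, concentrated packets obey a continuous resonant equation, in the spirit of \cite{FGH}. On the sphere this equation retains the residue classes of the frequencies. We choose these classes so as to isolate a frequency doubling cascade.

2) We want to add $v$ to a solution starting near $u_*$. That solution may be chaotic, and $T\gg\log K$, so Gronwall's lemma is useless. However, the interaction \emph{energy}, integrated up to time $T$, is smaller than the symplectic size of a neighbourhood of $u_*$. An intersection theorem (Section \ref{sec:abstract}) then provides one true solution, starting near $u_*+v$, which at time $T$ is a superposition of a background solution and the grown packet. We need no control of this solution at intermediate times.

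The intersection theorem is a variant of Hofer's energy--capacity inequality \cite{Ho}, proved with generating functions as in \cite{Cha,Vi}. The idea that the Hamiltonian needs to be small only on the set being moved is taken from Usher \cite{Us}. Symplectic capacities were introduced in Hamiltonian PDEs by Kuksin \cite{Ku}.

3) A ball of $H^\sigma$ has capacity zero, so the highest frequencies need a separate argument. The separation of the eigenvalues of the sphere, on which \cite{FG} relies, implies here that these frequencies only rotate by a common phase. We pin this phase with one reference mode (Sections \ref{sec:reg} and \ref{sec:scheme}).

\section{Functional setting}

\subsection{Spaces of functions}
All functions are zonal from now on. Let $\vartheta\in[0,\pi]$ be the distance to the pole, and give $\Sp$ the measure $\frac2\pi\sin^2\vartheta\,d\vartheta$. The functions $e_k=\sin k\vartheta/\sin\vartheta$, $k\ge1$, form an orthonormal basis, and $D=\sqrt{1-\Delta}$ satisfies $De_k=ke_k$. We write $\|u\|_a=\|D^au\|_{L^2}$ and $\|u\|=\|u\|_0$. Gradients refer to the real product $\langle u,v\rangle={\rm Re}\,(u,v)_{L^2}$. After multiplication of $u$ by $e^{-\ii t}$, \eqref{nls} becomes
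\[
\ii\dot u=D^2u+\nabla H(u),\qquad H(u)=\frac16\int_{\Sp}|u|^6 .
\]

The letter $N$ denotes a dyadic integer. $P_N$ is the projector on the modes $N\le k<2N$, and $P_{\le N}$, $P_{<N}$, $P_{\ge N}$ are the corresponding sums. For $u=\sum a_k(t)e^{-\ii k^2t}e_k$ we set $\|u\|_{X^b}^2=\sum\|a_k\|^2_{H^b(\R)}$, and $X^b(I)$ is the restriction space. Let $0<b'<\frac12<b<1-b'$ and $|I|\le2\pi$. It is standard (see \cite{BGT}) that $X^b\subset C(\R;L^2)$, that multiplication by ${\bf 1}_I$ is bounded on $X^{b'}$, and that
\begin{equation}\label{duhamel}
\Big\|\int_{t_0}^te^{-\ii(t-t')D^2}F(t')\,dt'\Big\|_{X^b(I)}\lesssim|I|^{1-b-b'}\|F\|_{X^{-b'}(I)},\qquad t_0\in I.
\end{equation}

\subsection{Multilinear estimates}
Let $u_j=P_{N_j}u_j$ with $N_1\ge\dots\ge N_6$, and let $\tilde u_j$ be $u_j$ or $\bar u_j$. Set
\[
\Lambda=\int_\R\int_{\Sp}\tilde u_1\cdots\tilde u_6,\qquad
\Lambda^0=\frac1\pi\int_\R\Big(\int_{\Sp}\tilde u_1\tilde u_2\Big)\Big(\int_0^\pi\tilde u_3\cdots\tilde u_6\,d\vartheta\Big)dt .
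\]
The function $e_k$ is a polynomial of degree $k-1$ in $\cos\vartheta$. Hence only modes with $|k_1-k_2|\le8N_3$ contribute to $\Lambda$, and in particular $N_1\sim N_2$. For the same reason, if $N_2\ge16N_3$, then $\Lambda^0$ is exactly the contribution of $k_1=k_2$. We put $\Lambda'=\Lambda-\Lambda^0$ if $N_2\ge16N_3$ and exactly one of $u_1,u_2$ is conjugated. Otherwise we put $\Lambda'=\Lambda$.

\begin{lemma}\label{lem:multi}
For every $\epsilon>0$ there is $b'<\frac12$ such that
\begin{align}
|\Lambda'|&\lesssim N_1^{\epsilon-1/2}(N_3N_4N_5N_6)^{9/8}\prod\|u_j\|_{X^{b'}},\label{offdiag}\\
|\Lambda^0|&\lesssim N_3^\epsilon N_4N_5N_6\prod\|u_j\|_{X^{b'}}.\label{diag}
\end{align}
In \eqref{diag} the frequencies of $u_1,u_2$ may be arbitrary.
\end{lemma}

The proof is in Appendix \ref{app}. Summing over dyadic blocks we get
\begin{equation}\label{subcrit}
\|D^a(u_1\bar u_2u_3\bar u_4u_5)\|_{X^{-b'}}\lesssim\sum_i\|D^au_i\|_{X^{b'}}\prod_{j\ne i}\|D^{1+\epsilon}u_j\|_{X^{b'}},\qquad a\ge1 .
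\end{equation}
With \eqref{duhamel} this gives the usual subcritical local theory in $H^a$, $a>1$, as in \cite{BGT}. In particular the flow is continuous, and its Galerkin approximations converge uniformly on bounded time intervals and compact sets of data.

\begin{definition}
Let $1<a<\frac98$. An \emph{$(a,M)$-envelope} is a positive nonincreasing sequence $\rho=(\rho_N)$ with $\rho_N\le2^{104}\rho_{2N}$ and $\rho_N\le MN^{-a}$. We set $\|u\|_\rho=\sup_N\|P_Nu\|/\rho_N$.
\end{definition}

Given $N_0$, write $u^l=P_{<N_0}u$ and $u^h=P_{\ge N_0}u$, and define
\[
c(u)=\frac3\pi\int_0^\pi|u|^4d\vartheta,\qquad H^\circ(u)=H(u^l)+\tfrac12c(u^l)\|u^h\|^2,\qquad H^\sharp(u)=H(u^h).
\]
A Hamiltonian $G=\alpha_1H+\alpha_2H^\circ+\alpha_3H^\sharp$ with $\alpha_j\in[0,1]$ is called \emph{admissible}. We set $c_G(u)=\alpha_1c(u)+\alpha_2c(u^l)+\alpha_3c(u^h)$. In the rest of this section $\rho$ is an $(a,M)$-envelope, $G$ is admissible, $0<\epsilon<(a-1)/2$, and constants depend only on $a,M,\epsilon$.

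\begin{lemma}\label{lem:field}
Assume $\|P_Nu\|_{X^{b'}}\lesssim\rho_N$ for all $N$. Then $\|P_N\nabla G(u)\|_{X^{-b'}}\lesssim\rho_N$. Moreover
\[
\|P_N(\nabla G(u)-c_G(u)u)\|_{X^{-b'}}\lesssim N^{\epsilon-4(a-1)}\rho_N
\]
for $N\ge N_0$, and for all $N$ if $G=H$. The Hessian of $G$ at $u$ and the multiplication by $c_G(u)$ are bounded from $X^{b'}$ to $X^{-b'}$.
\end{lemma}

\begin{proof}
Test $\nabla H(u)$ against $f=P_Nf$ with $\|f\|_{X^{b'}}=1$, and expand dyadically. Consider first the terms $\Lambda'$. If $f$ is one of the two highest factors, \eqref{offdiag} gives the sum $\rho_NN^{\epsilon-1/2}N^{4(9/8-a)}=\rho_NN^{\epsilon-4(a-1)}$. Otherwise we use $N^{9/8}\rho_{N_2}\lesssim N_1^{9/8-a}$ and get $\sum_{N_1\ge N}\rho_{N_1}N_1^{\epsilon-4(a-1)}$, which obeys the same bound.

The terms $\Lambda^0$ with $f$ in the highest pair add up to $c(P_{\le N/16}u)P_Nu$. By \eqref{diag} this has norm $O(\rho_N)$, and it differs from $c(u)P_Nu$ by $O(N^{\epsilon-a}\rho_N)$. The other terms $\Lambda^0$ give $N^\epsilon\sum_{N_1\ge N}\rho_{N_1}^2\lesssim N^{\epsilon-a}\rho_N$. Since $a>4(a-1)$, the first two claims hold for $H$.

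In the Hessian, two factors are test functions and four are $u$. The product of any four of the $\rho_{N_j}$ is $\lesssim(N_3N_4N_5N_6)^{-a}$, so the terms $\Lambda'$ are summable. In a term $\Lambda^0$, either the test functions form the highest pair, and we use \eqref{diag} and Cauchy--Schwarz, or we gain a factor $N_1^{\epsilon-a}$. The bound for multiplication by $c(u)$ follows from \eqref{diag}. Finally $H^\circ$ and $H^\sharp$ are sums of terms of the same kinds.
\end{proof}

\subsection{Hamiltonian structure}
Let $V$ be the range of $P_{\le N_\infty}$. No constant will depend on $N_0$ or $N_\infty$. We restrict $G$ to $V$ and consider the equation $\ii\dot u=D^2u+\nabla G(u)$ on $V$. In the variable $x(t)=e^{\ii tD^2}u(t)$ it reads $\ii\dot x=\nabla G_t(x)$, where $G_t=G\circ e^{-\ii tD^2}$. For $I=[t_0,t_1]$ we denote by $\phi$ the map $x(t_0)\mapsto x(t_1)$, and we set $\Theta(x(t_0))=\int_Ic_G(u(t))\,dt$.

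\begin{proposition}\label{prop:step}
There is $h>0$ such that, if $|I|\le h$ and $\|x\|_\rho,\|x'\|_\rho\le8$, then $\|P_Nu\|_{X^b(I)}\lesssim\rho_N$ and
\begin{gather}
\|\phi(x)-x\|_\rho\le\tfrac1{100},\qquad\|d\phi(x)-{\rm Id}\|_{L^2\to L^2}\le\tfrac12,\label{nearid}\\
|\Theta(x)|\le1,\qquad|\Theta(x)-\Theta(x')|\lesssim\|x-x'\|^{1/2},\label{theta}\\
\|P_N(\phi(x)-e^{-\ii\Theta(x)}x)\|\lesssim N^{\epsilon-4(a-1)}\rho_N.\label{freeze}
\end{gather}
Estimate \eqref{freeze} holds for $N\ge N_0$, and for all $N$ if $G=H$. The same statements hold backwards in time.
\end{proposition}

\begin{proof}
By \eqref{duhamel} and Lemma \ref{lem:field}, for small $h$ the Duhamel map sends $\{u:\|P_Nu\|_{X^b(I)}\le C\rho_N\ \forall N\}$ into itself and contracts the $X^b(I)$ distance. This gives the first bound and \eqref{nearid}. By \eqref{diag}, $|\Theta|\lesssim|I|^{1-2b'}$ and
\[
|\Theta(x)-\Theta(x')|\lesssim\sum_NN^\epsilon\min(\|x-x'\|,N^{-1}),
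\]
which gives \eqref{theta}. For \eqref{freeze}, compare $P_Nu$ with the solution of $\ii\dot y=D^2y+c_G(u(t))y$ having the same initial value, using \eqref{duhamel} and Lemma \ref{lem:field} again.
\end{proof}

\begin{lemma}[Generating function]\label{lem:gen}
For $\|m\|_\rho<6$ there is a unique $x=x(m)$ with $\|x\|_\rho\le8$ and $m=\frac12(x+\phi(x))$. The map $m\mapsto x(m)$ is $2$-Lipschitz in $L^2$. There is a function $S=S[G,I]$, smooth in $m$, in $I$ and in the coefficients of $G$, which vanishes if $|I|=0$ and satisfies
\[
\phi(x)-x=-\ii\nabla S(m),\qquad\partial_{t_1}S(m)=G_{t_1}(\phi(x)).
\]
If $G$ depends on a parameter $\tau$, then $\partial_\tau S(m)=\int_I(\partial_\tau G)(u(t))\,dt$.
\end{lemma}

\begin{proof}
By \eqref{nearid}, $x\mapsto m-\frac12(\phi(x)-x)$ is a contraction. The path $\xi(t)=x(t)-m$ is a critical point of
\[
\int_I\Big(G_t(m+\xi)-\tfrac12\langle\ii\dot\xi,\xi\rangle\Big)dt
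\]
among paths with $\xi(t_1)=-\xi(t_0)$. Let $S(m)$ be the critical value. Its derivatives can be computed with $\xi$ held fixed, which gives $\nabla S$ and $\partial_\tau S$. For $\partial_{t_1}S$, rescale $I$ to $[0,1]$ first and use $\frac d{dt}G_t(x(t))=(\partial_tG_t)(x(t))$.
\end{proof}

\section{An abstract intersection result and its application to (NLS)}\label{sec:abstract}

\subsection{Abstract intersection result}
Let $V=V_1\oplus V_2$ be an orthogonal splitting of a finite dimensional complex Hilbert space, with projectors $\Pi_1,\Pi_2$. Fix $x_*\in V_1$, $r>0$ and integers $p,\ell\ge1$. For $1\le j\le p$ and $\lambda\in[0,\ell]$ let $S_j^\lambda:V\to\R$ be given, with $S_j^0=0$. We assume that these functions are smooth on $V\times[n,n+1]$ for each integer $n<\ell$, and that $\nabla S_j^\lambda$ and $\partial_\lambda S_j^\lambda$ are bounded. A \emph{$\lambda$-chain} is a sequence $x_0,\dots,x_p\in V$ such that
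\begin{gather}
x_j-x_{j-1}=-\ii\nabla S_j^\lambda(m_j),\qquad m_j=\tfrac12(x_{j-1}+x_j),\label{chain}\\
\|\Pi_1x_0-x_*\|\le r,\qquad\|\Pi_1x_p-x_*\|\le r,\qquad\Pi_2(x_0+x_p)=0.\label{ends}
\end{gather}

\begin{theorem}\label{thm:chain}
Assume that $|\sum_j\partial_\lambda S_j^\lambda(m_j)|\le r^2/(10\ell)$ for every $\lambda$ and every $\lambda$-chain. Then there exists an $\ell$-chain.
\end{theorem}

\begin{proof}
For $\xi\in V_1$, $\eta\in\R$ and $d,\mu\in V^p$ define
\begin{gather*}
F_\lambda=g(\xi,\eta)+\mathcal Q(d,\mu)+\sum_jS_j^\lambda(x_*+\xi+\mu_j),\\
g=r^2\Big(\frac{\eta^3}3-\eta\Big)+\eta\|\xi\|^2,\qquad
\mathcal Q=-\sum_j\langle\ii d_j,\mu_j\rangle+\frac12\sum_{l<j}\langle\ii d_j,d_l\rangle .
\end{gather*}

\emph{Critical points give chains.} The equations $\nabla_\mu F_\lambda=\nabla_dF_\lambda=0$ read
\[
\ii d_j=\nabla S_j^\lambda(x_*+\xi+\mu_j),\qquad 2\mu_j=\sum_{l<j}d_l-\sum_{l>j}d_l .
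\]
So $x_0=x_*+\xi-\frac12\sum d_l$ and $x_j=x_{j-1}+d_j$ satisfy \eqref{chain}, with $m_j=x_*+\xi+\mu_j$, and $\Pi_2(x_0+x_p)=0$. The other two equations are $\|\xi\|^2=r^2(1-\eta^2)$ and $\Pi_1(x_p-x_0)=2\ii\eta\xi$. Thus $\Pi_1x_0-x_*=(1-\ii\eta)\xi$ and $\Pi_1x_p-x_*=(1+\ii\eta)\xi$. Both have norm $r\sqrt{1-\eta^4}$, and \eqref{ends} holds.

\emph{Continuation in $\lambda$.} The form $\mathcal Q$ is nondegenerate, and $\partial_\eta g\to\infty$ as $(\xi,\eta)\to\infty$. Hence $|\nabla F_\lambda|\to\infty$ at infinity, uniformly in $\lambda$. By the hypothesis and compactness, $|\nabla F_\lambda|$ is bounded below on the set where $|\partial_\lambda F_\lambda|\ge r^2/(5\ell)$. Let $\psi(t)={\rm sign}(t)(|t|-r^2/(5\ell))_+$. The $\lambda$-dependent vector field $-\psi(\partial_\lambda F_\lambda)\nabla F_\lambda/|\nabla F_\lambda|^2$ is then bounded and locally Lipschitz. Its flow from $0$ to $\ell$ is a homeomorphism $\Phi$ with $|F_\ell\circ\Phi-F_0|\le r^2/5$.

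Suppose that $F_\ell$ has no critical point. Then the flow of $-\nabla F_\ell/|\nabla F_\ell|^2$ is complete. Conjugating it by $\Phi$ we obtain a continuous flow $\Gamma_\tau$ with
\begin{equation}\label{descent}
F_0\circ\Gamma_\tau\le F_0-\tau+\tfrac25r^2,\qquad\tau\ge0 .
\end{equation}

\emph{A degree argument.} Choose linear coordinates in which $\mathcal Q=|y_+|^2-|y_-|^2$, and let $\Omega=\{\|\xi\|<r,\ 0<\eta<2\}$. We have $g\ge g(0,1)=-\frac23r^2$ on $\Omega$, and $g\ge0$ on $\partial\Omega$. Let $\gamma(\tau,y)$ be the image under $\Gamma_\tau$ of the point $(\xi,\eta,y_+,y_-)=(0,1,0,y)$. Suppose that $\gamma(\tau,y)$ has $y_-=0$ and $(\xi,\eta)\in\bar\Omega$. Then \eqref{descent} gives
\[
-\tfrac23r^2\le g(\xi,\eta)\le-\tfrac23r^2-|y|^2-\tau+\tfrac25r^2<0 .
\]
So $(\xi,\eta)\notin\partial\Omega$ and $|y|^2+\tau\le\frac25r^2$. Therefore the degree at $0$ of $y\mapsto y_-(\gamma(\tau,y))$, on the open set where $(\xi,\eta)\in\Omega$, is defined and independent of $\tau$. It equals $1$ for $\tau=0$ and $0$ for $\tau=r^2$, a contradiction.
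\end{proof}

\subsection{Application to (NLS)}
We call $u_*\in H^s_z$ \emph{$s$-stable} if the solutions starting in some neighbourhood of $u_*$ in $H^s_z$ are uniformly bounded in $H^s$ for $t\ge0$. In Sections \ref{sec:packet}--\ref{sec:scheme} we prove the following result by means of Theorem \ref{thm:chain}.

\begin{theorem}\label{thm:two}
A finite linear combination of the $e_k$ is $s$-stable for at most one $s\in(1,\frac{21}{20})$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be the set of $s\in(1,\frac{21}{20})$ for which some finite combination with coefficients in $\mathbb Q+\ii\mathbb Q$ is $s$-stable. It is at most countable by Theorem \ref{thm:two}. The set of $s$-stable points is open, so it is empty for $s\notin\Sigma$. The closed sets $\{u_0:\sup_{t\ge0}\|u(t)\|_s\le n\}$ then have empty interior, and Baire's theorem applies.
\end{proof}

\section{A growing wave packet}\label{sec:packet}

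This section proves the next proposition. Its case $Q={\rm Id}$, $z(0)=v$ gives Theorem \ref{thm:finite}. Limits are taken as $K\to\infty$.

\begin{proposition}\label{prop:packet}
Let $s>1$ and $\varrho,R>0$. There are constants $C,M_1$, functions $v=v_K$ with frequencies in $[K/C,CK]$ and $\|v\|_s\to\varrho$, and times $T\in2\pi\mathbb N$ with $T\le CK^{4(s-1)}$, with the following property. Let $Q$ be the projector on $K'\le k<K''\le\infty$, where $K'/K\to0$ and $K''/K\to\infty$. Let $z=Qz$ solve $\ii\dot z=D^2z+Q(|z|^4z)$, and assume that for some real $\alpha=\alpha_K$
\begin{equation}\label{close}
\|z(0)-e^{\ii\alpha}v\|_a=o(K^{a-s}),\qquad a\in\{1,s\}.
\end{equation}
Then, for large $K$, $\sup_{[0,T]}\|z(t)\|_s\le M_1$ and $\|z(T)\|_s>R$.
\end{proposition}

\subsection{The resonant equation and its limit}
The resonant part of the nonlinearity is
\[
\mathcal R(z)=\frac1{2\pi}\int_0^{2\pi}e^{\ii tD^2}\big(|e^{-\ii tD^2}z|^4e^{-\ii tD^2}z\big)\,dt .
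\]
We use Herr's critical quintilinear estimate \cite{He}. Applied to free solutions, it says that the associated multilinear map satisfies
\begin{equation}\label{herr}
\|\mathcal R(z_1,\dots,z_5)\|_a\lesssim\sum_i\|z_i\|_a\prod_{j\ne i}\|z_j\|_1,\qquad a\ge1 .
\end{equation}

Let $\mathcal P$ be the closure of the periodic sequences in $\ell^\infty(\Z)$, and let $\E$ denote the mean value. For periodic $\Psi_1,\dots,\Psi_5$ define the singular series
\begin{equation}\label{series}
\fS(\Psi_1,\dots,\Psi_5)(k)=\sum_{\alpha\in\mathbb Q/\Z}e^{-2\pi\ii\alpha k^2}(\mathcal G_1\bar{\mathcal G}_2\mathcal G_3\bar{\mathcal G}_4\mathcal G_5)(\alpha),\qquad\mathcal G_j(\alpha)=\E_n\big[\Psi_j(n)e^{2\pi\ii\alpha n^2}\big].
\end{equation}
It converges uniformly, because Gauss sums with denominator $q$ are $O(q^{-1/2})$. The partial sum over $q\alpha=0$ is $q$ times the mean of $\Psi_1(k_1)\bar\Psi_2(k_2)\cdots\Psi_5(k_5)$ times the indicator of $k_1^2-k_2^2+k_3^2-k_4^2+k_5^2\equiv k^2\bmod q$. Taking $q=j!\to\infty$ we find
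\begin{equation}\label{positive}
|\fS(\Psi_1,\dots,\Psi_5)|\le\fS(\Psi_1',\dots,\Psi_5')\qquad\text{if }|\Psi_j|\le\Psi_j' .
\end{equation}
In particular $\fS$ extends to a bounded multilinear map on $\mathcal P$.

For $E_j=\xi_j^2>0$ let
\[
\Gamma(\xi)=\int_0^\infty\prod_{j=1}^6\sin(\xi_jx)\,\frac{dx}{x^4},\qquad\kappa(E_1,\dots,E_6)=\frac{\Gamma(\xi)}{(\xi_1\cdots\xi_6)^{1/2}} .
\]
Since $|\sin t|/\sqrt t\le\min(t^{1/2},t^{-1/2})$, we have $|\kappa|\le4$, and $\kappa$ extends continuously to $[0,\infty)^6\setminus\{0\}$.

Let $\mathcal B$ be the space of continuous $g:[0,\infty)\to\mathcal P$ such that $(1+E)^2\|g(E)\|_\infty\to0$ at infinity, normed by the supremum of this quantity. Define
\[
\mathcal T(g)(E_6)=\frac1{8\pi}\int\kappa(E_1,\dots,E_6)\,\fS(g(E_1),\dots,g(E_5))\,dE_1\cdots dE_4,
\]
where $E_1-E_2+E_3-E_4+E_5=E_6$ and $E_1,\dots,E_5>0$. The associated multilinear map is bounded on $L^1=L^1(dE;\mathcal P)$ and on $\mathcal B$, and
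\begin{equation}\label{tameT}
\|\mathcal T(g)\|_{\mathcal B}\lesssim\|g\|_{L^1}^4\|g\|_{\mathcal B}.
\end{equation}
We pass from profiles to functions on the sphere by
\[
J_Kg=\sum_{k\ge1}K^{-2}k^{1/2}\,g(k^2/K^2)(k)\,e_k,\qquad\text{and set}\quad|g|_s^2=\frac12\int_0^\infty E^s\,\E|g(E)|^2\,dE .
\]
Then $\|J_Kg\|_1\lesssim\|g\|_{\mathcal B}$. If $g$ has compact support, $K^{1-s}\|J_Kg\|_s\to|g|_s$.

\begin{lemma}\label{lem:limit}
$\|\mathcal R(J_Kg)-J_K\mathcal T(g)\|_1\to0$, uniformly on compact subsets of $\mathcal B$.
\end{lemma}

\begin{proof}
By \eqref{herr} and density, it suffices to treat five arguments $\varphi_j(E)\Psi_j$, with $\varphi_j$ compactly supported and $\Psi_j$ periodic. All frequencies are then $O(K)$. If $k_1^2-k_2^2+\dots-k_6^2=0$, then $\sum k_j$ is even, and the two hemispheres contribute equally to $\int\prod e_{k_j}$. Since $\sin^{-4}\vartheta=\vartheta^{-4}+O(\vartheta^{-2})$ on $(0,\pi/2]$,
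\[
\int_{\Sp}e_{k_1}\cdots e_{k_6}=\frac4\pi K^3\,\Gamma(k_1/K,\dots,k_6/K)+O(K).
\]
We sum over $k_1,\dots,k_5$ with Lemma \ref{lem:circle}, and substitute $d\xi_j=dE_j/(2\xi_j)$. This shows that the coefficients of the two functions differ by $o(K^{-3/2})$, uniformly in $k_6=O(K)$.
\end{proof}

\subsection{A finite dimensional cascade}
Let $\mathcal M=\{0,1,2,4,\dots,2^n\}$, and let $E_m=\xi_m^2=\mu^2+m$ for $m\in\mathcal M$. Given weights $\omega_m>0$, consider on $\mathbb C^{\mathcal M}$ the system
\begin{equation}\label{toy}
\ii\dot Z_m=\frac{\partial\mathcal H}{\partial\bar Z_m},\qquad\mathcal H=\frac13\int_0^\infty\!\!\int_0^{2\pi}\Big|\sum_m\omega_mZ_me^{\ii m\theta}\sin(\xi_mx)\Big|^6\frac{d\theta}{2\pi}\frac{dx}{x^4}.
\end{equation}

\begin{lemma}\label{lem:toy}
Let $s>1$ and $R>1$. There are $n$, $\mu>0$ and a nonempty open cone of weights for which \eqref{toy} has a solution with $\sum E_m^s|Z_m(t_1)|^2>R\sum E_m^s|Z_m(0)|^2$ for some $t_1>0$.
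\end{lemma}

\begin{proof}
The conclusion is an open condition, and a common factor in the weights only rescales time. So we may take $\omega_0=2$ and $\omega_m=1$ for $m\ne0$. The mass $\mathsf m=\sum|Z_m|^2$ is conserved; we fix $\mathsf m=1/(4\mu^2)$. Write
\[
Z_0=e^{\ii\alpha}\sqrt{\mathsf m-y},\qquad Z_{2^j}=e^{\ii\alpha}\zeta_j,\qquad y=|\zeta|^2 .
\]
Then $\ii\dot\zeta=\partial\mathcal H_\mu/\partial\bar\zeta$, where $\mathcal H_\mu(\zeta)=\mathcal H(\sqrt{\mathsf m-y},\zeta)$. The sum in \eqref{toy} equals, up to a phase,
\[
\sqrt{1-4\mu^2y}\;\frac{\sin\mu x}\mu+\Xi,\qquad\Xi=\sum_j\zeta_je^{\ii2^j\theta}\sin(\xi_{2^j}x).
\]
We expand in powers of $\Xi,\bar\Xi$ for small $\mu$. For $\xi>3\mu$ one has
\begin{gather*}
\int_0^\infty\frac{\sin^6\mu x}{x^4}dx=\frac{\pi\mu^3}8,\qquad
\int_0^\infty\frac{\sin^4\mu x\,\sin^2\xi x}{x^4}dx=\frac{\pi\mu^3}6,\\
\int_0^\infty\Big(\frac{\sin\mu x}{\mu x}\Big)^3\frac{\sin\xi x}xdx=\frac\pi2 .
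\end{gather*}
Hence the terms of degree at most two add up to
\[
\tfrac{8\pi}3\mu^3\big((\mathsf m-y)^3+3y(\mathsf m-y)^2\big)=\tfrac{8\pi}3\mu^3(\mathsf m^3-3\mathsf my^2+2y^3)={\rm const}+O(\mu).
\]
The choice $\omega_0=2$ is what cancels the term linear in $y$. In degree three, the integral in $\theta$ leaves only $\zeta_j^2\bar\zeta_{j+1}$ and its conjugate, with coefficient $\frac{3\pi}4(1-4\mu^2y)^{3/2}$. The coefficients of higher degree converge as $\mu\to0$, by dominated convergence. So $\mathcal H_\mu-\mathcal H_\mu(0)$ converges in $C^2_{\rm loc}$ to a polynomial
\[
\mathcal H_0=\frac{3\pi}4\sum_{j<n}(\zeta_j^2\bar\zeta_{j+1}+\bar\zeta_j^2\zeta_{j+1})+O(|\zeta|^4).
\]

For the cubic part of $\mathcal H_0$, the substitution $\zeta_j=\ii a_j$ with $a_j$ real gives a dyadic model of the type studied in \cite{KP}:
\[
\dot a_j=\tfrac{3\pi}4(a_{j-1}^2-2a_ja_{j+1}),\qquad a_{-1}=a_{n+1}=0 .
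\]
It conserves $\sum2^ja_j^2$, so each $\ddot a_j$ is bounded, and $\dot a_j\to0$ whenever $a_j$ converges. Start from $(1,0,\dots,0)$. As $a_n$ is nondecreasing, it converges, and so $a_{n-1}\to0$. By descending induction $a_j\to0$ for all $j<n$. Thus $\sum2^{js}a_j^2$ goes from $1$ to the limit $2^{n(s-1)}$.

Choose $n$ with $2^{n(s-1)}>R$. By scaling, small solutions for $\mathcal H_0$ follow those of its cubic part, so one of them also grows by a factor larger than $R$. Fix it, and let $\mu\to0$. The mode $m=0$ contributes at most $\mu^{2s}\mathsf m=\mu^{2s-2}/4$ to the sums, and this tends to $0$.
\end{proof}

\subsection{Growth for the limit equation}

\begin{lemma}\label{lem:profile}
Let $s>1$ and $R>1$. There is a solution $g\in C^1([0,T_*];\mathcal B)$ of $\ii\dot g=\mathcal T(g)$ such that $g(0)$ has compact support in $(0,\infty)$ and $|g(T_*)|_s>R|g(0)|_s$.
\end{lemma}

\begin{proof}
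Apply Lemma \ref{lem:toy} with $2R^2$ in place of $R$. Take $q,\Psi_m,\beta_m$ from Lemma \ref{lem:arith}, such that the weights $\omega_m=(\beta_m/\xi_m)^{1/2}$ lie in the resulting cone. Take also $\Phi$ and $\lambda$ from that lemma; they depend on a large parameter $Y$. After a rescaling of time, the solution $Z$ of Lemma \ref{lem:toy} satisfies
\[
\ii\dot Z_{m_6}=\frac q{8\pi}\sum_{m_1-m_2+m_3-m_4+m_5=m_6}\kappa(E_{m_1},\dots,E_{m_6})\prod_{j=1}^6\beta_{m_j}^{1/2}\;Z_{m_1}\bar Z_{m_2}Z_{m_3}\bar Z_{m_4}Z_{m_5}.
\]
Choose $f\in C_c^\infty(\R)$ with $0\le f\le1$, $f=1$ on $[0,1]$ and $\int f^2\le2$. For each $y$, $f(y)Z(f(y)^4t)$ solves the same system. Define Schwartz functions $\varphi_m(t,\cdot)$ and a profile $\tilde g$ by
\begin{gather*}
\int e^{\ii xy}\varphi_m(t,x)\,dx=\beta_m^{-1/2}f(y)Z_m(f(y)^4t),\\
\tilde g(t,E)=\sum_{m\in\mathcal M}\eta^{-1}\varphi_m\Big(t,\frac{E-E_m}\eta\Big)\Phi\Psi_m .
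\end{gather*}

We let $\eta\to0$ and $Y\to\infty$, with $q$ and $Z$ fixed. By \eqref{positive} and \eqref{arith1}, $\lambda^{-1}\mathcal T$ preserves the space $\{g=\Phi g\}$, and its multilinear $L^1$ norm on this space is bounded independently of $Y$. The $L^1$ norm of $\tilde g$ is bounded too. In $\lambda^{-1}\mathcal T(\tilde g)$ we insert \eqref{arith2} and replace $\kappa$ by its value at the centres $E_{m_j}$. By dominated convergence the error is $o(1)$ in $L^1$. What remains are convolutions of the $\varphi_m$, which the Fourier transform turns into the products in the system for $Z$. Hence
\[
\sup_{0\le t\le t_1}\|\ii\partial_t\tilde g-\lambda^{-1}\mathcal T(\tilde g)\|_{L^1}\to0 .
\]

Let $g(0)$ be $\tilde g(0)$ with its $m$-th term smoothly cut off to $|E-E_m|\le\sqrt\eta$, and solve $\ii\dot g=\lambda^{-1}\mathcal T(g)$. By Gronwall's lemma $g$ exists on $[0,t_1]$ and $\|g-\tilde g\|_{L^1}\to0$. By \eqref{tameT} it stays in $\mathcal B$. At $t=0$,
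\[
\frac{2\eta}{\E\Phi}|g(0)|_s^2\to\sum_mE_m^s\beta_m\|\varphi_m(0)\|_{L^2}^2\le\frac1\pi\sum_mE_m^s|Z_m(0)|^2 .
\]
Since $g=\Phi g$, the function $x\mapsto\eta\,(\E|g(t_1,E_m+\eta x)|^2/\E\Phi)^{1/2}$ converges in $L^1_{\rm loc}$ to $\beta_m^{1/2}|\varphi_m(t_1,x)|$. By Fatou's lemma and Plancherel's theorem,
\[
\liminf\frac{2\eta}{\E\Phi}|g(t_1)|_s^2\ge\frac1{2\pi}\sum_mE_m^s|Z_m(t_1)|^2 .
\]
It remains to fix $\eta$ and $Y$ and to rescale time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:packet}]
By Lemma \ref{lem:profile} and homogeneity, there is a solution $g$ with $|g(0)|_s=\varrho$ and $|g(T_*)|_s>R$. Put
\[
\nu=K^{1-s},\qquad v=\nu J_Kg(0),\qquad T=2\pi\lfloor T_*\nu^{-4}/2\pi\rfloor .
\]
We may assume $\alpha=0$. Conservation of energy gives $\|z(t)\|_1\lesssim\nu$.

Let $z_n=z(2\pi n)$, and suppose $\|z_n\|_s\le M'$ for a constant $M'$. Fix $\epsilon<(s-1)/2$. By interpolation, $\|z_n\|_{1+\epsilon}^8\lesssim\nu^8K^{8\epsilon}=o(\nu^4)$. Since $e^{-2\pi\ii D^2}={\rm Id}$, \eqref{duhamel} and \eqref{subcrit} give
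\[
\|z_{n+1}-z_n+2\pi\ii Q\mathcal R(z_n)\|_a=o(\nu^4)\|z_n\|_a,\qquad a\in\{1,s\},
\]
and $\|z(t)\|_s\le2\|z_n\|_s$ in between. By \eqref{herr}, $\|z_{n+1}\|_s\le(1+C_0\nu^4)\|z_n\|_s$ for large $K$, with $C_0$ independent of $M'$. So the bound $M'=2\varrho e^{C_0T_*}$ propagates up to time $T$, and we take $M_1=2M'$.

Let $\tilde z_n=\nu J_Kg(2\pi n\nu^4)$. We have $\|({\rm Id}-Q)J_Kg'\|_1\to0$ uniformly for $g'$ in compact subsets of $\mathcal B$. With Lemma \ref{lem:limit} this gives $\|\tilde z_{n+1}-\tilde z_n+2\pi\ii Q\mathcal R(\tilde z_n)\|_1=o(\nu^5)$. By \eqref{herr} and Gronwall's lemma, $\|z(T)-\nu J_Kg(T_*)\|_1=o(\nu)$. Project on $k\le AK$, and let $K\to\infty$ and then $A\to\infty$. We obtain $\liminf\|z(T)\|_s\ge|g(T_*)|_s>R$.
\end{proof}

\section{The regularization step}\label{sec:reg}

We now assume that Theorem \ref{thm:two} fails. So a finite combination $u_*$ is both $s$-stable and $\sigma$-stable, where $1<s<\sigma<\frac{21}{20}$. There are $\varrho,M_0>0$ such that, for $a\in\{s,\sigma\}$, the solutions of \eqref{nls} satisfy
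\begin{equation}\label{stable}
\|u(0)-u_*\|_a\le2\varrho\quad\Longrightarrow\quad\sup_{t\ge0}\|u(t)\|_a\le M_0-1 .
\end{equation}
Take $v,T,M_1$ from Proposition \ref{prop:packet} with $R=M_0$, and put $M=2M_0+M_1$. Note that $\|v\|\sim K^{-s}$. From now on $K$ is large, and constants may depend on everything except $K$ and $N_\infty$.

\subsection{Choice of the parameters}
Let $\delta=\sigma-s$. Choose dyadic integers
\[
K_1\sim K^{1-20\delta},\quad K_2\sim K^{1-3\delta},\quad K_3\sim K^{1-\delta},\quad K_4\sim K^{1+\delta/100},\quad K_5\sim K^{1+\delta/50}.
\]
We split $u=u^l+u^h$ at $N_0=K_2$. We use three envelopes:
\begin{align*}
\rho_N&=MN^{-s}\min\{1,(K_4/N)^{102}\},\\
\rho'_N&=\max\big\{M_0N^{-\sigma}\min(1,K_1/N),\ \min(4\|v\|,M_0N^{-\sigma})\big\},\\
\rho''_N&=\max\big\{2\rho_N',\ \min(4\|v\|,M_1N^{-s})\big\}.
\end{align*}
All three are $(s,M)$-envelopes, and $\rho'$ is a $(\sigma,M)$-envelope. The first will contain all the orbits we use. The second will describe the background, and the third the background together with the packet. For $N\ge K_2/16$ one checks that
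\begin{equation}\label{flat}
\rho_N'\lesssim\min(K^{-s},N^{-\sigma}),\qquad\rho_N''\lesssim\min(K^{-s},N^{-s}).
\end{equation}
We set $r=\rho_{K_5}/100$. Since $(K_4/K_5)^{102}\sim K^{-1.02\delta}$,
\begin{equation}\label{radius}
r\ge K^{-s-1.05\delta},\qquad rK_5^\sigma\to0 .
\end{equation}
Since $\sigma-1<\frac1{20}$, we have $(1-20\delta)(\sigma-1)>s-1$. So we can fix $0<\epsilon<\min(\delta,s-1)/100$ and $c_0>0$ such that
\begin{equation}\label{slow}
TK_1^{\epsilon-4(\sigma-1)}+TK_4^{\epsilon-4(s-1)}\le K^{-c_0}.
\end{equation}
Finally we fix $h$, with $2\pi/h$ an integer, such that Proposition \ref{prop:step} holds for $a=s$ and $a=\sigma$.

\subsection{Decoupling of the Hamiltonian}

\begin{lemma}\label{lem:decouple}
Let $|I|\le h$. If $\|P_Nu\|_{X^b(I)}\lesssim\rho''_N$ and $\|P_Nw\|_{X^b(I)}\lesssim\rho'_N$ for all $N$, then
\[
\Big|\int_I(H-H^\circ-H^\sharp)(u)\,dt\Big|+\Big|\int_I(H-H^\circ)(w)\,dt\Big|=o(r^2/T).
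\]
\end{lemma}

\begin{proof}
Let $\nu=K^{1-s}$, so that $T\lesssim\nu^{-4}$. By \eqref{radius} it suffices to prove the bound $K^{-2s+2\epsilon-17\delta/8}\nu^4$.

Every dyadic term of $H(u)-H(u^l)-H(u^h)$ has $N_1\ge K_2>N_6$. By \eqref{offdiag}, its part $\Lambda'$ is bounded by a constant times
\[
N_1^\epsilon(\rho_{N_1}'')^2\prod_{j=3}^6N_1^{-1/8}N_j^{9/8}\rho''_{N_j}.
\]
By \eqref{flat}, $\sum_{N_1\ge K_2}N_1^\epsilon(\rho''_{N_1})^2\lesssim K^{-2s+2\epsilon}$. Using $K_1^{1-\sigma}\lesssim\nu$, we also have
\begin{align*}
\sum_{N<K_2}N_1^{-1/8}N^{9/8}\rho_N''&\lesssim(K_1/K_2)^{1/8}K_1^{1-\sigma}+K_2K^{-s}\lesssim K^{-17\delta/8}\nu,\\
\sum_{K_2\le N\le N_1}N_1^{-1/8}N^{9/8}\rho_N''&\lesssim\sup_{N\ge K_2}N\rho''_N\lesssim\nu .
\end{align*}
So the parts $\Lambda'$ satisfy the required bound. The parts $\Lambda^0$ add up to
\[
\frac12\sum_{N\ge K_2}\int_I\big(c(P_{\le N/16}u)-c(P_{\le N/16}u^h)\big)\|P_Nu\|^2dt .
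\]
Subtract $\frac12\int_Ic(u^l)\|u^h\|^2dt$. In each remaining term, one of the four factors inside $c$ has frequency at least $K_2/16$. By \eqref{diag} and \eqref{flat} these terms are $O(K^{-3s+4\epsilon})$ in total, which is smaller than required. This proves the bound for $u$.

The same bound holds for $w$, since $\rho'\le\rho''$. It remains to estimate $\int_IH^\sharp(w)\,dt$. Its parts $\Lambda^0$ have just been treated. By \eqref{flat}, $\sup_{N\ge K_2}N\rho_N'\lesssim K^{-\delta/\sigma}\nu$. So its parts $\Lambda'$ give $K^{-2s+2\epsilon-4\delta/\sigma}\nu^4$, and $4/\sigma>17/8$.
\end{proof}

\subsection{Extension of the generating functions}
Let $G$ be admissible and $|I|\le h$. Let $S=S[G,I]$ be given by Lemma \ref{lem:gen} for the envelope $\rho$. We extend $S$ to all of $V$ in such a way that the high modes still rotate by a common phase.

Choose a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,2]$, $\chi=0$ on $[5,\infty)$ and $|\chi'|\le1$. Choose a smooth $\psi$ with $\psi(t)=t$ on $[0,1]$ which is constant for large $t$. Define
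\[
\mathsf p(m)=\sum_N\chi\Big(\frac{\|P_Nm\|}{\rho_N}\Big)P_Nm,\qquad A(m)=2\tan\Big(\tfrac12\Theta\big(x(P_{<K_5}\mathsf p(m))\big)\Big).
\]
With $y=P_{\ge K_5}m$ we set
\[
\tilde S[G,I](m)=S(\mathsf p(m))+\tfrac12A(m)\big(\psi(\|y\|^2)-\|\mathsf p(y)\|^2\big).
\]
This function is smooth and vanishes if $|I|=0$. Its gradient and its derivatives with respect to $I$ and $G$ are bounded.

\begin{lemma}\label{lem:cutoff}
Let $x,x'\in V$ satisfy $x'-x=-\ii\nabla\tilde S(m)$, where $m=\frac12(x+x')$. Put $\gamma=K_4^{\epsilon-4(s-1)}$.

(i) There is a real $\alpha$ such that $\|P_N(x'-e^{\ii\alpha}x)\|\lesssim\gamma\rho_N$ for all $N\ge K_5$.

(ii) Assume that $\|P_Nm\|\le\rho_N$ for $N\ge K_5$, and that $\|x\|_\rho\le1$ or $\|x'\|_\rho\le1$. Then $\|m\|_\rho<2$, $\tilde S=S$ near $m$, and $x'=\phi(x)$. Moreover $\big|\|P_Nx'\|-\|P_Nx\|\big|\lesssim\gamma\rho_N$ for all $N\ge K_4$.
\end{lemma}

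\begin{proof}
(i) We have $\|P_{\ge K_5}\mathsf p(m)\|\le K^{-1}$. By \eqref{theta}, the phase in the definition of $A$ differs from $\Theta(x(\mathsf p(m)))$ by $O(K^{-1/2})=O(\gamma)$. Now $e^{-\ii\Theta}-1=-\ii\tan(\Theta/2)(e^{-\ii\Theta}+1)$. So \eqref{freeze} gives
\[
\big\|P_N\big((\nabla S)(\mathsf p(m))-A(m)\mathsf p(m)\big)\big\|\lesssim\gamma\rho_N,\qquad N\ge K_5 .
\]
The differential of $\mathsf p$ is block diagonal with norm at most $6$, and $A$ does not depend on $y$. Hence $P_N\nabla\tilde S(m)=A'P_Nm+O(\gamma\rho_N)$ for $N\ge K_5$, where $A'=A(m)\psi'(\|y\|^2)$ is real and independent of $N$. This gives (i), with $e^{\ii\alpha}=(2-\ii A')/(2+\ii A')$.

(ii) Near $m$ the second term of $\tilde S$ vanishes. So $\|x'-x\|_\rho\le\frac6{100}$ by \eqref{nearid}, and $\|m\|_\rho<2$. Thus $\tilde S=S$ near $m$, and the points $m\pm\frac\ii2\nabla S(m)$ are $x(m)$ and $\phi(x(m))$. The last claim follows from \eqref{freeze}.
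\end{proof}

\section{The deformation scheme}\label{sec:scheme}

\subsection{Construction of the chains}
The packet acts on the low modes through its mass, by the term $\frac12c(u^l)\|u^h\|^2$ of $H^\circ$. This term is not negligible, so we give the background a mode of the same mass. Set
\[
x_*=u_*+\|v\|e_{K_3}+25r\,e_{K_5}.
\]
The last term is the reference mode. Let $U$ be the unitary involution which exchanges $e_{K_3}$ and $\hat v=v/\|v\|$ and fixes their orthogonal complement. It preserves $x^l$, $\|x^h\|$ and $P_{\ge K_4}x$. Let
\[
\mathcal K=\big\{x:\ \|P_{\le K_5}x-x_*\|\le r,\quad\|P_Nx\|\le\rho_N\text{ for }N>K_5\big\}.
\]
This set is compact in $H^\sigma$. We have $K_3^\sigma K^{-s}\to0$. With \eqref{radius}, this gives $\|x-u_*\|_\sigma\to0$ and $\|Ux-u_*-v\|_s\to0$, uniformly on $\mathcal K$. By \eqref{stable} we can therefore choose $N_\infty>K_5$, depending on $K$, such that the flow of $H$ on $V$ satisfies
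\begin{equation}\label{galerkin}
\sup_{[0,T]}\|u(t)\|_\sigma\le M_0\ \text{ if }u(0)\in\mathcal K\cap V,\qquad\sup_{[0,T]}\|u(t)\|_s\le M_0\ \text{ if }u(0)\in U\mathcal K\cap V .
\end{equation}

We apply Theorem \ref{thm:chain} with $\Pi_1=P_{\le K_5}$, $n_*=T/h$, $p=3n_*$ and $\ell=2n_*$. The functions $S_1^\lambda,\dots,S_p^\lambda$ are, in this order,
\[
\mathsf A_0,\dots,\mathsf A_{n_*-1},\qquad\mathsf B_0\circ U,\dots,\mathsf B_{n_*-1}\circ U,\qquad-\mathsf C_{n_*-1}\circ U,\dots,-\mathsf C_0\circ U .
\]
The functions $\mathsf A_n,\mathsf B_n,\mathsf C_n$ vanish for $\lambda\le2n$ and do not depend on $\lambda$ for $\lambda\ge2n+2$. In between they equal $\tilde S[G,I]$, with $I$ and $G$ given by the following table, where $\tau\in[0,1]$ and $H^\flat=H^\circ+H^\sharp$.
\[
\begin{array}{c|c|c|c|c}
\lambda&I&\mathsf A_n&\mathsf B_n&\mathsf C_n\\\hline
2n+\tau&[nh,(n+\tau)h]&H^\circ&H^\sharp&H^\flat\\
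2n+1+\tau&[nh,(n+1)h]&(1-\tau)H^\circ+\tau H&H^\sharp&(1-\tau)H^\flat+\tau H
\end{array}
\]
A chain thus has three legs. The first evolves the background. The second, read in the variable $Ux$, evolves the packet and leaves the low modes fixed. The third runs the full equation backwards.

\subsection{Estimates on the chains}
Fix $\lambda\in[2n,2n+2]$ and a $\lambda$-chain, and let $t$ be the right end point of the interval $I$ in the table. The estimates below are uniform in $\lambda$ and in the chain.

\begin{lemma}\label{lem:tails}
We have $\|P_Nx_j\|\le\rho_N$ for all $j$ and all $N\ge K_5$. In particular $x_0,x_p\in\mathcal K$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cutoff}(i) and \eqref{slow}, there are real $\alpha_j$ such that
\[
\|P_N(x_j-e^{\ii\alpha_j}x_0)\|\lesssim K^{-c_0}\rho_N,\qquad N\ge K_5 .
\]
By \eqref{ends}, both $P_{K_5}x_0$ and $P_{K_5}x_p$ lie within $r$ of $25r\,e_{K_5}$. Hence $|e^{\ii\alpha_p}-1|\le\frac2{25}+o(1)$. For $N>K_5$ we have $P_Nx_p=-P_Nx_0$, and it follows that $\|P_Nx_0\|\lesssim K^{-c_0}\rho_N$. As $\|P_{K_5}x_0\|\le26r<\rho_{K_5}/2$, the lemma follows.
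\end{proof}

Let $w=x_{n_*}$ and $z=Ux_{2n_*}$ be the end points of the first two legs.

\begin{lemma}\label{lem:legs}
Lemma \ref{lem:cutoff}(ii) applies to all steps of the first two legs and to the step $\mathsf C_n$. Moreover
\[
\|x_n\|_{\rho'}\le1,\qquad\|z\|_{\rho''}\le1,\qquad z^l=w^l,\qquad\|z^h\|=\|w^h\|.
\]
If $\lambda=\ell$, then $\|z\|_s>M_0$.
\end{lemma}

\begin{proof}
We argue by induction along the chain. By Lemma \ref{lem:tails}, at each step we need only check that the current point has $\rho$-norm at most $1$. The blocks $K_4\le N<K_5$ cause no difficulty: they start with norm at most $r\le\rho_N/100$, and by Lemma \ref{lem:cutoff}(ii) and \eqref{slow} their norms change by $o(\rho_N)$ in total. So it suffices to check the bound $MN^{-s}$ for the blocks $N<K_4$.

\emph{First leg.} As $x_0\in\mathcal K$, this bound follows from \eqref{galerkin}. Hence $x_0,\dots,x_n$ is an orbit of $H$, and $\|x_j\|_\sigma\le M_0$. This gives $\|P_Nx_j\|\le\rho_N'$ for $N\le K_1$. For $N>K_1$ we have $\|P_Nx_0\|\le\rho_N'/2$, by \eqref{radius}. We apply \eqref{freeze} inductively, with the envelope $\rho'$ and $a=\sigma$. By \eqref{slow} these blocks move by $O(K^{-c_0}\rho_N')$ in total, up to a common phase. So $\|x_j\|_{\rho'}\le1$ for $j\le n$.

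One more step gives $w=x_{n+1}$. Thus $\|w\|_{\rho'}\le2$ and, for some real $\alpha$,
\[
\|P_N(w-e^{\ii\alpha}x_0)\|\lesssim K^{-c_0}\rho_N',\qquad N\ge K_2 .
\]
By \eqref{flat} it follows that $\|w^h\|\le2\|v\|$ and $(w,e_{K_3})=e^{\ii\alpha}\|v\|(1+o(1))$.

\emph{Second leg.} It starts at $Uw=w+\big((w,e_{K_3})-(w,\hat v)\big)(\hat v-e_{K_3})$. Since $|(w,\hat v)|\lesssim K^{-\sigma}$,
\[
(Uw)^h-e^{\ii\alpha}v=w^h+o(1)\,v+O(K^{-s})\,e_{K_3}.
\]
For $a\in\{1,s\}$ we have $\|w^h\|_a\lesssim K_2^{a-\sigma}=o(K^{a-s})$. So $(Uw)^h$ satisfies \eqref{close}. The flow of $H^\sharp$ fixes the low modes and preserves the mass of the high modes. By Proposition \ref{prop:packet} it keeps the $H^s$ norm of the high modes below $M_1$. The bound $MN^{-s}$ therefore holds along the second leg, up to and including $z$. This also covers the step $\mathsf C_n$, which starts at $z$. We obtain $z^l=w^l$ and $\|z^h\|=\|w^h\|\le2\|v\|$, and hence $\|z\|_{\rho''}\le1$. If $\lambda=\ell$, then $t=T$, and Proposition \ref{prop:packet} gives $\|z^h\|_s>M_0$.
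\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
We check the hypothesis of Theorem \ref{thm:chain}. On $[2n,2n+2]$ only $\mathsf A_n,\mathsf B_n,\mathsf C_n$ depend on $\lambda$. By Lemma \ref{lem:legs}, their derivatives along a chain are given by Lemma \ref{lem:gen}.

In the first row of the table,
\[
\sum_j\partial_\lambda S_j^\lambda(m_j)=h\big(H_t^\circ(w)+H_t^\sharp(z)-H_t^\flat(z)\big)=h\big(H_t^\circ(w)-H_t^\circ(z)\big)=0,
\]
because $z^l=w^l$ and $\|z^h\|=\|w^h\|$. In the second row,
\[
\sum_j\partial_\lambda S_j^\lambda(m_j)=\int_I(H-H^\circ)(u_1)\,dt'-\int_I(H-H^\flat)(u_2)\,dt' .
\]
Here $u_1$ and $u_2$ are solutions for admissible Hamiltonians. In the variable $x$, the first starts at $x_n$ and the second ends at $z$. By Lemma \ref{lem:legs} and Proposition \ref{prop:step}, they obey the envelopes $\rho'$ and $\rho''$ in $X^b(I)$. By Lemma \ref{lem:decouple} the sum is $o(r^2/T)$. Since $\ell=2T/h$, the hypothesis of Theorem \ref{thm:chain} holds for large $K$.

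So there is an $\ell$-chain. Read its third leg backwards, setting $y_j=Ux_{p-j}$ for $0\le j\le n_*$. Then
\[
y_{j+1}-y_j=-\ii\nabla\tilde S\big[H,[jh,(j+1)h]\big]\Big(\frac{y_j+y_{j+1}}2\Big),\qquad y_{n_*}=z,
\]
and $y_0\in U\mathcal K$ by Lemma \ref{lem:tails}. We repeat the induction from the start of the proof of Lemma \ref{lem:legs}, now with the second bound in \eqref{galerkin}. It shows that $(y_j)$ is an orbit of $H$ and that $\|y_j\|_s\le M_0$ for all $j$. But $\|y_{n_*}\|_s=\|z\|_s>M_0$ by Lemma \ref{lem:legs}. This contradiction proves Theorem \ref{thm:two}. \qed

\appendix
\section{Technical Lemmata}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:multi}]
It suffices to prove the estimates with norms $X^b$, where $b>\frac12$ is arbitrarily close to $\frac12$. Indeed, $H^{1/3}(\R)\subset L^6(\R)$ gives the crude bounds $N_1^C\prod\|u_j\|_{X^{1/3}}$ for $\Lambda'$ and $N_3^C\prod\|u_j\|_{X^{1/3}}$ for $\Lambda^0$, and multilinear interpolation then concludes. We normalize $\|u_j\|_{X^b}=1$, and we omit arbitrarily small powers of the frequencies.

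By the divisor bound for sums of two squares, $\|\sum_{k\sim N}a_ke^{-\ii k^2t}\|_{L^4(0,2\pi)}\lesssim N^\epsilon\|a\|_{\ell^2}$. We have $|e_k(\vartheta)|\lesssim\mu_j(\vartheta):=\min(N_j,1/\sin\vartheta)$ for $k\sim N_j$. By the usual transfer to $X^b$, and interpolation with the trivial $L^\infty$ bound,
\begin{equation}\label{Lp}
\|u_j(\cdot,\vartheta)\|_{L^p_t}\lesssim N_j^{1/2-2/p}\mu_j(\vartheta),\qquad4\le p\le\infty .
\end{equation}
Put $B=N_4N_5N_6$. Then $\int_0^\pi\mu_3\mu_4\mu_5\mu_6\,d\vartheta\lesssim B\log(2N_3)$. Taking $p=4$ for $j\ge3$, and using $X^b\subset L^\infty_tL^2$ for $j=1,2$, we get \eqref{diag}.

For \eqref{offdiag} we use H\"older's inequality in $t$ for fixed $\vartheta$. The density $\sin^2\vartheta$ absorbs $\mu_1\mu_2$, so the integral in $\vartheta$ always gives the factor $B$. We split the form according to the largest modulation, that is, the largest time frequency of the coefficients $a_k(t)$. Either all modulations are at most $L=N_3^2$, or one is $\sim L$ and the others are $\lesssim L$, for a dyadic $L>N_3^2$. In both cases $|\sum\pm k_j^2|\lesssim L$. Since $|k_1^2\pm k_2^2|\ge N_1|k_1-k_2|$,
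\[
|k_1-k_2|\lesssim J:=\min(N_3,L/N_1).
\]
If $J\ll1$, then $k_1=k_2$, $N_2\ge16N_3$, and exactly one of $u_1,u_2$ is conjugated. Such a piece does not contribute to $\Lambda'$.

So let $J\gtrsim1$. By Cauchy--Schwarz we may assume that $u_1,u_2$ have frequencies in intervals of length $O(J)$. Their $L^\infty_t$ norms are then $\lesssim J^{1/2}\mu_j$. The subtracted diagonal part corresponds to intervals of length one, so it obeys the same bounds.

\emph{The case $L=N_3^2$.} With $u_1,u_2$ in $L^\infty_t$ and the others in $L^4_t$, we get $JB\le BN_3^2/N_1$. With $u_1,u_2$ in $L^4_t$ and the others in $L^8_t$, we get $(N_3B)^{1/4}B$. The geometric mean of these bounds is $N_1^{-1/2}(N_3B)^{9/8}$.

\emph{The case $L>N_3^2$.} Put the factor of modulation $\sim L$ in $L^2_t$. Its norm is $\lesssim L^{-b}\mu_j$ times the square root of its number of modes. If it is $u_1$ or $u_2$, put the other of these in $L^\infty_t$ and the rest in $L^8_t$. Otherwise put $u_1,u_2$ in $L^\infty_t$ and the rest in $L_t^6$. We have $B\le N_3^3$ and $J\le(N_3L/N_1)^{1/2}$. So in both situations \eqref{Lp} gives at most
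\[
JL^{-b}N_3^{1/2}B^{7/6}\le L^{1/2-b}N_1^{-1/2}N_3B^{7/6}\le L^{1/2-b}N_1^{-1/2}(N_3B)^{9/8}.
\]
This is summable in $L$.
\end{proof}

The next lemma is the classical Hardy--Littlewood asymptotic. Let $\mathfrak q(\xi)=\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2+\xi_5^2$. Let $\varpi_E$ be the surface measure on $\{\mathfrak q=E\}$ divided by $|\nabla\mathfrak q|$.

\begin{lemma}\label{lem:circle}
Let $\Psi_1,\dots,\Psi_5$ be periodic and $W\in C_c(\R^5)$. As $K\to\infty$,
\[
K^{-3}\sum_{\mathfrak q({\bf k})=k^2}W\Big(\frac{\bf k}K\Big)\Psi_1(k_1)\bar\Psi_2(k_2)\cdots\Psi_5(k_5)=\fS(\Psi_1,\dots,\Psi_5)(k)\int W\,d\varpi_{k^2/K^2}+o(1).
\]
This holds uniformly in $k$, and uniformly for $W$ in a compact family with a common compact support.
\end{lemma}

\begin{proof}
First let $W=\prod W_j(\xi_j)$ with $W_j$ smooth. The sum equals $\int_0^1f_1\bar f_2f_3\bar f_4f_5\,e^{-2\pi\ii tk^2}dt$, where $f_j(t)=\sum_nW_j(n/K)\Psi_j(n)e^{2\pi\ii tn^2}$ and we take the $W_j$ real. Every $t$ can be written $t=\alpha+\tau/K^2$, where $\alpha$ has denominator $q\le K$ and $|\tau|\le K/q$. Weyl's inequality \cite[Lemma 3.18]{B93} then gives $K^{-1}|f_j(t)|\lesssim q^{-1/2}(1+|\tau|)^{-1/2}$. The fifth power of this bound is summable in $\alpha$ and integrable in $\tau$. For fixed $\alpha$ and $\tau$, $K^{-1}f_j\to\mathcal G_j(\alpha)\int W_j(\xi)e^{2\pi\ii\tau\xi^2}d\xi$. Dominated convergence and Fourier inversion give the claim, uniformly in $k$.

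A general $W$ is a uniform limit of linear combinations of such products. The error is controlled by applying the first case to a fixed nonnegative product, with $\Psi_j=1$.
\end{proof}

\begin{lemma}\label{lem:arith}
Let $\mathcal M$ be a finite set of nonnegative integers, and $\mathcal O\subset(0,\infty)^{\mathcal M}$ a nonempty open cone. There are an integer $q$ and periodic indicator functions $\Psi_m$, $m\in\mathcal M$, whose means $\beta_m$ form a vector of $\mathcal O$, with the following property. For every $Y\ge2$ there are a periodic indicator function $\Phi$ and $\lambda>0$ such that $\E(\Phi\Psi_m)=\beta_m\E\Phi>0$ and
\begin{align}
\fS(\Phi,\dots,\Phi)&\le3\lambda\Phi,\label{arith1}\\
\fS(\Phi\Psi_{m_1},\dots,\Phi\Psi_{m_5})&=\lambda q\,\beta_{m_1}\cdots\beta_{m_5}\big(1+O(Y^{-1/2})\big)\Phi\Psi_{m_6}.\label{arith2}
\end{align}
Here $m_6=m_1-m_2+m_3-m_4+m_5$, and $\Psi_{m_6}=0$ if $m_6\notin\mathcal M$.
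\end{lemma}

\begin{proof}
Let $L=\max\mathcal M$. By the prime number theorem in progressions, there are distinct primes $p_m\equiv1\bmod8L!$ with $(p_m)\in\mathcal O$. By quadratic reciprocity, every nonzero integer of modulus at most $L$ is a nonzero square modulo each $p_m$.

By Weil's bound for character sums, every sign pattern of a given length occurs among consecutive Legendre symbols modulo any sufficiently large prime. So there are a further odd prime $p_*$ and an integer $n_0$ such that, for $-2L\le m\le3L$, the number $n_0+m$ is a nonzero square modulo $p_*$ if $m\in\mathcal M$, and a nonsquare otherwise. By the Chinese remainder theorem we can also require $n_0+m\equiv p_m^2\bmod p_m^3$ for $m\in\mathcal M$.

Put $q=p_*\prod p_m^3$, and let $\Psi_m$ be the indicator of $\{k:k^2\equiv n_0+m\bmod q\}$. It vanishes for $m\in[-2L,3L]\setminus\mathcal M$. For $m\in\mathcal M$ the congruence has $2p_m$ solutions modulo $p_m^3$, and two solutions modulo each other prime power of $q$. So $\beta_m$ is proportional to $p_m$.

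Let $q'$ be $8$ times the product of the odd primes $p\le Y$ not dividing $q$. Let $\Phi$ be the indicator of $\{k^2\equiv1\bmod q'\}$, and put $\lambda=q'(\E\Phi)^5$. Let $k$ range over the support of $\Phi\Psi_m$. By Hensel's lemma, for every $j$ the square $k^2$ is equidistributed among the classes modulo $(qq')^j$ lying above its class modulo $qq'$. At the prime $p_m$, this is seen by writing $k=p_mk'$ with $k'^2\equiv1\bmod p_m$.

In \eqref{series} write $\alpha=\alpha_1+\alpha_2$, where the denominator of $\alpha_1$ divides a power of $qq'$ and that of $\alpha_2$ is prime to $qq'$. The series factorizes accordingly. By equidistribution only the $\alpha_1$ with $qq'\alpha_1=0$ contribute, and their sum is $qq'\prod_j\E(\Phi\Psi_{m_j})\,\Phi\Psi_{m_6}$. The sum over $\alpha_2$ is $1+O(\sum_{n>Y}n^{-3/2})$. This proves \eqref{arith2}. The same computation with $q'$ in place of $qq'$ gives \eqref{arith1}, since $\sum_{n\ge1}n^{-3/2}<3$.
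\end{proof}

\end{document}
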